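\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newfont{\cyrr}{wncyr10}
\def\Sh{\mbox{\cyrr Sh}}
\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\F{\mathbf{F}}
\def\Av{\mathbb{E}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cL{\mathcal{L}}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}
\def\bd{\mathbf{d}}
\def\f{\mathfrak{f}}
\def\Gal{\mathrm{Gal}}
\def\Sel{\mathrm{Sel}}
\def\ord{\mathrm{ord}}
\def\End{\mathrm{End}}
\def\rk{\mathrm{rank}}
\def\coker{\mathrm{coker}}

\title{Rank companion curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

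\begin{document}

\begin{abstract}
Call two elliptic curves over $\Q$ {\em rank companions} if their quadratic twists by $d$ have the same Mordell--Weil rank for every $d$. We prove that if $\Gal(\Q(E[2])/\Q)\cong S_3$, then every rank companion of $E$ is isogenous to $E$. In fact, for every elliptic curve $A/\Q$ not isogenous to $E$, there are infinitely many quadratic fields over which the rank of $A$ grows and the rank of $E$ does not.
\end{abstract}

\maketitle

\section{Introduction}

The quadratic twists of an elliptic curve carry a large collection of arithmetic invariants, and one would like to know when two curves can share them. Mazur and Rubin \cite{MR} call two elliptic curves {\em $n$-Selmer companions} if corresponding quadratic twists always have isomorphic $n$-Selmer groups. The results on this subject include
\begin{itemize}
\item criteria for companionship, and non-isogenous examples \cite{MR,spencer},
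\item a converse for $n=2$, which recovers the $2$-torsion module \cite{yu},
\item an isogeny criterion that uses the $p$-Selmer groups over all finite extensions, for almost all $p$ \cite{chiu}.
\end{itemize}
Apart from parity, none of this work gives a way to tell two curves apart by the odd Selmer groups of their twists over a fixed field.

Letting $n$ grow leads to a question about ranks. Zarhin \cite{ZP} asked whether an abelian variety is determined up to isogeny by its ranks over all finite extensions. The version for quadratic twists asks for the same conclusion from much less information.

\begin{ques}
\label{q}
Does the function $d\mapsto\rk\,E^d(\Q)$ determine an elliptic curve $E/\Q$ up to isogeny?
\end{ques}

\begin{defn}
Elliptic curves $E$ and $A$ over $\Q$ are {\em rank companions} if $\rk\,E^d(\Q)=\rk\,A^d(\Q)$ for every $d\in\Q^\times$.
\end{defn}

Theorem \ref{main} answers Question \ref{q} affirmatively whenever $\Gal(\Q(E[2])/\Q)\cong S_3$, and so for $100\%$ of elliptic curves ordered by height. It says that for {\em any} curve $A$ not isogenous to $E$, there are infinitely many $d$ such that $A^d$ has positive rank and $E^d$ has rank zero. Combined with a recent converse theorem, this shows that $E$ and $A$ are $n$-Selmer companions for only finitely many $n$ (Corollary \ref{fin}).

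The hard case is the one where the twists of $E$ and $A$ always have the same root number, as they do for the $7$-Selmer companions of \cite{MR}. Then the twists we want have density zero, by Smith's theorem \cite{smith}. If $A$ is $y^2=f(x)$, we look for them among the values of $f$, and we must carry out an exact descent on $E$ in this thin family. When the relevant binary form splits into linear factors, such descents can be done by making every factor prime. This is the method of Koymans and Pagano \cite{KP}; see also \cite{zywina}, and \cite{AW} for a quadratic factor. In our situation the form is usually a linear form times an irreducible cubic, and simultaneous prime values are not available.

Instead we pull back by a family of maps of degree two. This gives twists $d=-uvGG'$ with $u,v$ linear and $G,G'$ cubic (\S\ref{family}). The forms $G$ and $G'$ are indexed by points and lines in a plane, and the forms $v$ by the incidences between them. There are far more incidences than points and lines. This lets us prescribe the factorization of $v$ independently of any information about $G$ and about $G'$ (\S\ref{separate}). The Selmer group also depends on residue symbols {\em between} the primes of $G$ and $G'$, which we cannot control. We remove that dependence with auxiliary primes (\S\ref{continued} and \S\ref{aux}).

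The descent is in the style of \cite{MR10,KMR}. Products of elements of a cubic field that lie in a fixed plane also underlie Heath-Brown's work \cite{HB}. The deepest analytic inputs are the theorems of Leng \cite{leng} and Leng--Sah--Sawhney \cite{LSS}, which are used in Appendix \ref{app}. In \S\ref{last} we describe what the method does not prove.

\subsection*{Notation}
We write $\Av$ for an average, $\omega(m)$ and $\tau(m)$ for the numbers of prime factors and divisors of $m$, and $[Z]$ for the set of integers in $[1,Z]$. Isogenies are over $\Q$.

\section{Local conditions}

Throughout the paper, $E/\Q$ is an elliptic curve with $\Gal(\Q(E[2])/\Q)\cong S_3$, and $A$ is an elliptic curve
$$
y^2=f(x)=x^3+ax+b,\qquad a,b\in\Z.
$$
Its twist $A^d$ is $dy^2=f(x)$. Let $\Delta$ be the minimal discriminant of $E$, and $\psi$ the quadratic character of $\Q(\sqrt\Delta)$. Let $V=E[2]=E^d[2]$, and let $K$ be a cubic subfield of $\Q(V)$. Then
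\begin{equation}
\label{cubic}
H^1(\Q,V)=\ker\bigl(N_{K/\Q}:K^\times/K^{\times2}\to\Q^\times/\Q^{\times2}\bigr).
\end{equation}

For a place $\ell$, let $H_\ell=H^1(\Q_\ell,V)$, with Tate pairing $\langle\ ,\ \rangle_\ell$. Write $c_\ell$ for the localization of a global class $c$. Let $L_\ell(d)\subset H_\ell$ be the Kummer image of $E^d(\Q_\ell)$, and for finite $\ell$ let $U_\ell$ be the unramified subgroup. The Tate pairings come from quadratic forms on the $H_\ell$. These forms sum to zero on global classes, and every $L_\ell(d)$ is a Lagrangian subspace for them (\cite{PR}, \cite[\S5]{KMR}).

\begin{defn}
For a finite set of places $\Sigma$, let $H(\Sigma)\subset H^1(\Q,V)$ be the group of classes unramified outside $\Sigma$. We call $\Sigma$ {\em large} if it contains $\infty,2,3,5,7$ and the primes dividing $\Delta\,\mathrm{disc}(f)$, and no nonzero element of $H(\Sigma)$ is trivial at every place of $\Sigma$.

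The {\em type} of a prime $\ell\nmid2\Delta$ is $\dim_{\F_2}E(\Q_\ell)[2]$. Types $0,1,2$ correspond to Frobenius elements of order $3,2,1$. Thus $\psi(\ell)=(-1)^i$ if $\ell$ has type $i$.
\end{defn}

Large sets exist by the Chebotarev theorem, and a finite set containing a large set is large.

\begin{lem}
\label{local}
Suppose $\Sigma$ is large and $\ell\notin\Sigma$ has type $i$.
\begin{enumerate}
\item We have $\dim U_\ell=i$. If $\ord_\ell d$ is even then $L_\ell(d)=U_\ell$, and otherwise $H_\ell=U_\ell\oplus L_\ell(d)$.
\item If $\ord_\ell d$ is odd, then the prime-to-$\ell$ torsion of $E^d(\Q_\ell)$ is killed by $2$, and $E^d(\Q_\ell)[2]\to E^d(\Q_\ell)/2^jE^d(\Q_\ell)$ is bijective for all $j\ge1$. The same holds for $A$.
\item If $i=1$, then $H_\ell$ has exactly one isotropic line $L_\ell$ other than $U_\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1) see \cite[\S2]{MR10}. In (2), inertia acts on the prime-to-$\ell$ torsion through $\pm1$, nontrivially. In (3), $H_\ell$ is a hyperbolic plane.
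\end{proof}

\begin{lem}
\label{global}
Suppose $\Sigma$ is large.
\begin{enumerate}
\item If $R$ is a finite set of primes outside $\Sigma$, then $H(\Sigma\cup R)/H(\Sigma)\cong\bigoplus_{\ell\in R}H_\ell/U_\ell$.
\item Linearly independent classes in $H^1(\Q,V)$ take any prescribed values in $U_p\cong\F_2$ for a positive proportion of the primes $p$ of type $1$.
\item Suppose $p\notin\Sigma$ has type $1$ and $H(\Sigma)$ is trivial at $p$. Then there is a unique nonzero $y_p\in H(\Sigma\cup\{p\})$ that is trivial on $\Sigma$, and $(y_p)_p$ generates $L_p$.
\end{enumerate}
\end{lem}

\begin{proof}
Assertion (1) and the existence of $y_p$ follow from Poitou--Tate duality. Since $\Sigma$ is large, $y_p$ is unique and is ramified at $p$. Its localization at $p$ is isotropic because all its other localizations are. For (2), note that $H^1(S_3,V)=0$ and $V$ is absolutely irreducible. So $h$ independent classes restrict to a surjection $G_{\Q(V)}\to V^h$, and the Chebotarev theorem applies.
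\end{proof}

\section{Main theorem}

\begin{thm}
\label{main}
Suppose $E$ and $A$ are non-isogenous elliptic curves over $\Q$, and $\Gal(\Q(E[2])/\Q)\cong S_3$. Then there are infinitely many squarefree integers $d$ such that
\begin{enumerate}
\item $A^d(\Q)$ is infinite,
\item $\Sel_{2^\infty}(E^d/\Q)$ is finite, and in particular $E^d(\Q)$ is finite.
\end{enumerate}
The class of $d$ in $\Q_\ell^\times/\Q_\ell^{\times2}$ may be prescribed at finitely many primes $\ell$.
\end{thm}

The proof occupies \S\S\ref{continued}--\ref{proofsect}. Here are some consequences.

\begin{cor}
Suppose $\Gal(\Q(E[2])/\Q)\cong S_3$. For an elliptic curve $A/\Q$ the following are equivalent:
\begin{enumerate}
\item $A$ is isogenous to $E$,
\item $A$ and $E$ have the same rank over every number field of degree at most $2$,
\item for all but finitely many squarefree $d$, if $A^d(\Q)$ is infinite then so is $E^d(\Q)$.
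\end{enumerate}
\end{cor}

\begin{proof}
Condition (2) says that $A$ and $E$ are rank companions, so (1)$\Rightarrow$(2)$\Rightarrow$(3). Theorem \ref{main} gives (3)$\Rightarrow$(1).
\end{proof}

The next corollary uses the $2$-converse theorem of the preprint \cite{OA}: an elliptic curve over $\Q$ with finite $2^\infty$-Selmer group has analytic rank zero and finite $\Sh$. Nothing else in this paper depends on \cite{OA}.

\begin{cor}
\label{fin}
Let $E$ and $A$ be as in Theorem \ref{main}. Then $L(A^d,1)=0\ne L(E^d,1)$ for infinitely many squarefree $d$. There is an integer $n_0\ge1$ such that $E$ and $A$ can be $n$-Selmer companions only if $n\mid n_0$. In particular, for each prime $p$, the $p$-power Selmer groups of the quadratic twists of $E$ determine its isogeny class.
\end{cor}

\begin{proof}
Take $d$ as in Theorem \ref{main}. The first assertion follows from \cite{OA} and Kolyvagin's theorem. For every $n$, the group $\Sel_n(E^d/\Q)$ is killed by $n_0=|E^d(\Q)|\cdot|\Sh(E^d/\Q)|$, while $\Sel_n(A^d/\Q)$ has an element of order $n$.
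\end{proof}

\begin{exa}
The curves $E=1026N1$ and $A=1026O1$ are non-isogenous $7$-Selmer companions, and the mod $2$ and mod $7$ representations of $E$ are surjective \cite[\S\S4, 7]{MR}. For $d$ as in Theorem \ref{main} we have $\Sel_7(E^d/\Q)\cong\Sel_7(A^d/\Q)\ne0$. So $E$ has infinitely many twists of rank zero with $\Sh(E^d/\Q)[7]\ne0$.
\end{exa}

\section{Local conditions, continued}
\label{continued}

From now on $A$ is not isogenous to $E$. Put $\nu=1$ if $A[2]\cong V$ as Galois modules, and $\nu=0$ otherwise.

If $\nu=1$, then by Faltings' theorem there is a largest $s\ge1$ for which there is a Galois isomorphism $\phi:A[2^s]\to E[2^s]$. We fix $\phi$ and use it to identify $A[2]$ with $V$. It also identifies $A^d[2^s]$ with $E^d[2^s]$. Let $\kappa_A$ and $\kappa_E$ be the Kummer maps modulo $2^s$ of $A^d$ and $E^d$.

\begin{lem}
\label{ell0}
Suppose $\nu=1$. There are infinitely many primes $\ell_0$ of type $2$ with the following property. Suppose $\ord_{\ell_0}d$ is odd and $Q\in E^d(\Q_{\ell_0})[2]$ is nonzero. Then there is a $P_0\in A^d(\Q_{\ell_0})[2]$ such that $\langle\phi\kappa_A(P_0),\kappa_E(Q)\rangle_{\ell_0}\ne0$.
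\end{lem}

\begin{proof}
Extend $\phi$ to a group isomorphism $\tilde\phi:A[2^{s+1}]\to E[2^{s+1}]$. The formula $\sigma\tilde\phi\sigma^{-1}-\tilde\phi=\zeta(\sigma)\circ2^s$ defines a cocycle $\zeta$ with values in $\End(V)$. It is not a coboundary, because $s$ is maximal. Since $V$ is a projective $\F_2[S_3]$-module, $H^1(S_3,\End(V))=0$. Hence $\zeta(G_{\Q(V)})$ is a nonzero subgroup of $\End(V)$, stable under conjugation.

An element of order $3$ makes $V$ a line over $\F_4$. Averaging over its powers shows that this subgroup contains the linear and antilinear parts of each of its elements. So it contains an invertible map. Choose $\ell_0$ outside a large set, of type $2$, with $\zeta(\mathrm{Frob}_{\ell_0})$ invertible.

For $P_0\in V$, comparing Kummer cocycles shows that $\kappa_E(P_0)-\phi\kappa_A(P_0)$ is the image of the unramified class $(\sigma\mapsto\zeta(\sigma)P_0)\in U_{\ell_0}$. The image of $\kappa_E$ is isotropic. So, up to sign, the pairing in the lemma is the pairing of this unramified class with the class of $Q$ in $L_{\ell_0}(d)$. As $P_0$ varies we obtain all of $U_{\ell_0}$, and the lemma follows from Lemma \ref{local}.
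\end{proof}

A {\em datum} is a large set $\Sigma$ together with classes $\bd=(d_\ell)_{\ell\in\Sigma}$, $d_\ell\in\Q_\ell^\times/\Q_\ell^{\times2}$. Put
$$
S(\bd)=\{c\in H(\Sigma):c_\ell\in L_\ell(d_\ell)\text{ for all }\ell\in\Sigma\},\qquad
\eta(\bd)=\prod_{\ell\in\Sigma}(d_\ell,\Delta)_\ell .
$$

\begin{lem}
\label{datum}
Any square classes at finitely many primes extend to a datum with $\dim S(\bd)=\nu$ and $\eta(\bd)=(-1)^\nu$. If $\nu=1$, we can also arrange that $\Sigma$ contains a prime $\ell_0$ as in Lemma \ref{ell0}, that $\ord_{\ell_0}d_{\ell_0}$ is odd, and that the generator $c_0$ of $S(\bd)$ is nonzero at $\ell_0$.
\end{lem}

\begin{proof}
Start with any datum extending the given classes, including such an $\ell_0$ and $d_{\ell_0}$ if $\nu=1$. Suppose $H_\ell$ is a plane. By duality, the group obtained by dropping the condition at $\ell$ maps onto an isotropic line in $H_\ell$. So replacing the condition at $\ell$ by the other isotropic line lowers $\dim S(\bd)$ by one if $S(\bd)$ is nontrivial at $\ell$, and raises it by one otherwise.

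Changing $d_\infty$ changes the sign $\eta(\bd)(-1)^{\dim S(\bd)}$. Indeed, if $\Delta<0$ then $H_\infty=0$ and $\eta$ changes. If $\Delta>0$ then $\eta$ is unchanged and $L_\infty(1),L_\infty(-1)$ are distinct lines. Choose $d_\infty$ to make the sign $+1$.

Adjoining a prime $p$ of type $1$, with $d_p=p$, preserves this sign. By Lemma \ref{global}(2), we can adjoin such primes until $S(\bd)=0$. This settles the case $\nu=0$.

If $\nu=1$, dropping the condition at $\ell_0$ now gives a group of dimension $2$. Choose $c_1\ne0$ in it, and adjoin one more prime $p$ of type $1$ with $(c_1)_p\ne0$. The new group $S(\bd)$ is generated by a class $c_0$ ramified at $p$. Reciprocity gives $\langle c_0,c_1\rangle_{\ell_0}=\langle c_0,c_1\rangle_p\ne0$.
\end{proof}

Fix such a datum for the rest of the paper. For a nonzero integer $m$, let $m^\circ$ be the part of $|m|$ prime to $\Sigma$. If an integer $d$ has the local classes $\bd$, then the product formula gives
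\begin{equation}
\label{sign}
\psi(d^\circ)=(-1)^\nu .
\end{equation}
If $\nu=1$, let $P_0$ be given by Lemma \ref{ell0} for the point $Q$ with Kummer class $(c_0)_{\ell_0}$. We say that $P\in A^d(\Q)$ is {\em well placed} if $P\in P_0+2^sA^d(\Q_{\ell_0})$, and $P\in2^sA^d(\Q_\ell)$ for all other $\ell\in\Sigma$.

\begin{defn}
A {\em shield} is a finite set $T$ of primes as in Lemma \ref{global}(3) such that $(y_p)_{p'}=0$ for all distinct $p,p'\in T$. Let $Y$ be the span of the $y_p$, so that $\dim Y=|T|$, and let $m_T=\prod_{p\in T}p$. For a finite set $R$ of primes outside $\Sigma\cup T$, let
$$
\lambda_R:Y\to\bigoplus_{\ell\in R}U_\ell
$$
be the localization map.
\end{defn}

By reciprocity, the condition $(y_p)_{p'}=0$ is symmetric in $p$ and $p'$. Likewise, for $c\in H(\Sigma\cup R)$ we have $\sum_{\ell\in R}\langle c,y_p\rangle_\ell=\langle c,y_p\rangle_p$. So Lemma \ref{global}(1) shows that $\coker\,\lambda_R$ is dual to
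\begin{equation}
\label{CR}
C_R=\{c\in H(\Sigma\cup R):c_p=0\text{ for all }p\in T\}/H(\Sigma).
\end{equation}

The next criterion involves no residue symbols between primes of $R$.

\begin{prop}
\label{crit}
Suppose $d$ has the local classes $\bd$, and the set of primes outside $\Sigma$ where $d$ has odd order is $T\sqcup R$, with $T$ a shield. Suppose $\lambda_R$ is injective with cokernel of dimension $\nu$. If $\nu=1$, suppose also that there is a well placed $P\in A^d(\Q)$ lying in $2A^d(\Q_p)$ for all $p\in T$. Then $\Sel_{2^\infty}(E^d/\Q)$ is finite.
\end{prop}

\begin{proof}
Let $S=\Sel_2(E^d/\Q)$, and let $S'\subset S$ be the subgroup of classes trivial on $R$. For $c\in S$ and $y\in Y$, reciprocity gives $\sum_{\ell\in R}\langle c,y\rangle_\ell=0$. Since $L_\ell(d)$ is dual to $U_\ell$ for $\ell\in R$, it follows that $\dim S/S'\le\nu$.

Given $c\in S'$, there is a $y\in Y$ such that $c-y$ is trivial on $T$. Then $c-y\in S(\bd)$. If $c=y$, then $\lambda_R(y)=0$, so $c=0$. Hence $S'$ embeds in $S(\bd)$, compatibly with localization at $\Sigma$. If $\nu=0$ we conclude that $S=0$.

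Suppose $\nu=1$, so $\dim S\le2$. The parity formula for Lagrangian Selmer structures \cite[Theorem 3.9]{KMR} gives
$$
\dim S\equiv\dim S(\bd)+|T|+\sum_{\ell\in R}\dim U_\ell=1+|T|+(|T|+1)\equiv0\pmod2 .
$$
By the Cassels--Tate pairing, the corank of $\Sel_{2^\infty}(E^d/\Q)$ is therefore $0$ or $2$. Suppose it is $2$. Then $S'$ contains some $c\ne0$, and $c$ lifts to $\tilde c\in\Sel_{2^s}(E^d/\Q)$. Consider the relation
$$
\sum_\ell\langle\phi\kappa_A(P),\tilde c\rangle_\ell=0 .
$$
By Lemma \ref{local}(2), $\tilde c$ vanishes on $R$ and $\kappa_A(P)$ vanishes on $T$. The latter also vanishes on $\Sigma-\{\ell_0\}$. Outside $\Sigma\cup T\cup R$ both classes are unramified. The remaining term, at $\ell_0$, is nonzero by the choice of $P_0$, since $c_{\ell_0}=(c_0)_{\ell_0}$. This is a contradiction.
\end{proof}

\section{A family of twists}
\label{family}

Let $\theta$ be the canonical root of $f$ in the algebra $\Q[x]/(f)$. For integers $x,x',u,t$ put
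\begin{align*}
t'&=(a-xx')u-t,\\
\alpha&=t+u(\theta^2+x\theta),&\beta&=t'+u(\theta^2+x'\theta),\\
v&=xt'+x't-(a(x+x')+b)u,&w&=tt'-b(x+x')u^2 .
\end{align*}
Let $G$ and $G'$ be the norms of $\alpha$ and $\beta$. Note that $G$ depends only on $(x,u,t)$, and $G'$ only on $(x',u,t')$. Direct expansion gives
\begin{gather}
\label{ab}
\alpha\beta=w+uv\theta,\\
\label{vv}
v=(x'-x)\bigl(t-(x^2+a)u\bigr)-f(x)u=x\bigl(t'-(x'^2+a)u\bigr)-x't'-bu,\\
\label{ww}
(x'-x)^2w\equiv-u^2f(x)f(x')\pmod v .
\end{gather}
Define
$$
d=-uvGG',\qquad X=-w/(uv).
$$
By \eqref{ab}, $\alpha\beta=-uv(X-\theta)$, so $d=(uv)^4f(X)$. If $d\ne0$, then $P=(X,(uv)^{-2})$ is a point of $A^d(\Q)$ with $2P\ne0$. Its Kummer class modulo $2$ is
\begin{equation}
\label{xi}
\xi=d(X-\theta)=GG'\alpha\beta .
\end{equation}
If $p\notin\Sigma$ divides $v$ but not $GG'$, then $\xi\equiv w^4\not\equiv0\pmod p$. Hence $\xi$ is trivial at $p$.

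If $x\ne x'$ are both large, then the binary form $uvGG'$ in $(u,t)$ has no repeated factor. Indeed, $G$ has discriminant $\mathrm{disc}(f)f(x)^2$, and similarly for $G'$. The roots $t/u$ of $G$ are $O(x)$, while those of $G'$ are $-xx'+O(x')$. At the root of $v$ we have $GG'=w^3\ne0$ by \eqref{ww}.

\begin{lem}
\label{class}
There are a modulus $M$, whose prime factors are the primes of $\Sigma$, and integers $x_0,u_0,t_0$ with $\gcd(u_0,t_0,M)=1$, such that the following hold for $(x,x',u,t)\equiv(x_0,x_0+1,u_0,t_0)\pmod M$.
\begin{enumerate}
\item For finite $\ell\in\Sigma$, the valuations of $u,v,G,G'$ are constant, and $d$ has class $d_\ell$.
\item If $\nu=1$, then $P$ satisfies the conditions for being well placed at the finite places, and $\prod_{\ell\in\Sigma-\{\infty\}}(G,\Delta)_\ell=-1$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a large $x_0$, and take $(x,x')=(x_0,x_0+1)$. As a function of $(u:t)$, $X$ has a simple pole at $(0:1)$. If $\theta_0\in\Q_\ell$ is a root of $f$, then $X-\theta_0$ has a simple zero over $\Q_\ell$. So the image of $\mathbf P^1(\Q_\ell)$ under $X$ contains neighborhoods of $\infty$ and of $\theta_0$. In any such neighborhood $f(X)$ takes every square class. We can therefore choose a primitive $(u,t)\in\Z_\ell^2$ for which $d$ has class $d_\ell$ and $P$ is as close as we like to $0$, or to $P_0$ if $\ell=\ell_0$.

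To adjust the product in (2), take $\ell$ ramified in $\Q(\sqrt\Delta)$ and $c\in\Z_\ell^\times$ with $(c,\Delta)_\ell=-1$. Multiplying $(u,t)\in\Z_\ell^2$ by $c$ fixes $X$ and multiplies $G$ by $c^3$. All the conditions are open, so the Chinese remainder theorem finishes the proof.
\end{proof}

\subsection*{Parameters}
Let $\gamma=1/(100C_0)$, where $C_0\ge1$ is the constant of Proposition \ref{gowers}. Let $N$ be large, and put
$$
\cL=\log N,\qquad z_0=\exp(\cL^{\gamma}),\qquad n=\lfloor\exp(\cL^{2\gamma})\rfloor,\qquad z=\exp(\cL^{1/10}).
$$
Each of $\cL,z_0,n,z,N$ eventually exceeds every fixed power of the one before it. Implied constants may depend on $E,A,\Sigma,M$.

We let $N\to\infty$ through values such that no Dirichlet $L$-function of conductor at most $z$ has a real zero greater than $1-c/\log z$, where $c>0$ is a small absolute constant. Such values exist by the Landau--Page theorem: if there is an exceptional character for a given $z$, replace $z$ by a number just below its conductor.

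Consider the pairs $(x,x')$ such that $x$ and $x'-x$ lie in $(n,2n]$, $x\equiv x_0\pmod M$, and $x'-x$ is a prime $\equiv1\pmod M$ not dividing $f(x)$. Each value of $f(x)/(x'-x)$ modulo $1$ comes from at most three pairs. Let $\Pi$ contain one pair for each value. Then $|\Pi|\gg n^2/\cL$. Let
$$
\cB=\{(u,t)\equiv(u_0,t_0)\bmod M:\ N<d_\infty u\le2N,\ n^4N<t\le2n^4N\},
$$
where $d_\infty=\pm1$, and let $\Omega=\Pi\times\cB$.

On $\Omega$ we have $G>0>G'$, $v\asymp n^5N$ and $|X|\asymp n^3$. So $d$ has the local classes $\bd$. If $\nu=1$, then $P$ is well placed and $\psi(G^\circ)=-1$.

\begin{defn}
A positive integer is {\em rough} if it has no prime factor $\le z$. A point of $\Omega$ is {\em rough} if $\gcd(u,t)=1$ and $(uGG')^\circ$ is rough. For such a point, let $R_1$ and $R_2$ be the sets of primes dividing $G^\circ$ and $(uG')^\circ$ to odd order, and let $R=R_1\cup R_2$.
\end{defn}

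The resultants of $u,G,G'$ are nonzero and smaller than $z$. So at a rough point their values are pairwise coprime outside $\Sigma$.

\section{Values of the cubic form}

\begin{defn}
Given constants $\epsilon,C_1>0$, call a rough point {\em special} if $2^{\omega(uGG')}\le\cL^{C_1}$ and $G^\circ=rr'$, where $r\le N^{1-\epsilon}$ and
\begin{itemize}
\item $r'$ is a product of primes of type $0$, if $\nu=0$,
\item $r'$ is a single prime of type $1$, if $\nu=1$.
\end{itemize}
\end{defn}

\begin{prop}
\label{sieve}
There are constants $\epsilon,C_1$ with the following property. Suppose $(x,x')\in\Pi$, and $m\le z^2$ is a product of distinct primes $\le z$ not dividing $M(x'-x)f(x)f(x')$. Then for at least $|\cB|/(m\cL^2)$ pairs $(u,t)\in\cB$, the point $(x,x',u,t)$ is special, $m\mid v$, and $v^\circ/m$ is rough.
\end{prop}

\begin{proof}
Let $\Lambda\subset\Z^2$ be the lattice of index $m$ defined by $m\mid v$. On $\Lambda$, the form $uGG'v/m$ is integral of degree $8$. It is nonzero modulo every $p\notin\Sigma$, by \eqref{vv}, \eqref{ww} and the definition of $\Pi$. Let $\cA$ be the set of $(u,t)\in\cB\cap\Lambda$ with $\gcd(u,t)=1$ and $(uGG'v/m)^\circ$ rough.

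\medskip\noindent{\em Step 1: level of distribution} (compare \cite{daniel}).
For rough $e$, let $\varrho(e)$ be the number of roots $\rho$ of $G(1,\rho)$ modulo $e$. This is also the number of roots of $f$, and $\varrho(p^j)=\varrho(p)\le3$. The points of $\cA$ with $e\mid G$ are partitioned among the lattices
$$
\Lambda_{e,\rho}=\{(u,t)\in\Lambda:t\equiv\rho u\bmod e\}.
$$
Call $(e,\rho)$ {\em admissible} if $e\le N^{2-\epsilon}$ and $\gcd(e,\rho-\rho_0)\le N^{3/4}$ for every integer root $\rho_0$ of $G(1,\cdot)$. We claim that $|\cA|\gg|\cB|/(m\log^8z)$, and that
\begin{equation}
\label{TI}
\sum_{(e,\rho)\text{ admissible}}\tau(e)\,\Bigl||\cA\cap\Lambda_{e,\rho}|-\frac{|\cA|}e\Bigr|\ll|\cA|z^{-1/3}.
\end{equation}

Suppose first that $\Lambda_{e,\rho}$ has a basis of vectors of length at most $N^{1-\epsilon/4}$, as it does for $e=1$. Then $\cB\cap\Lambda_{e,\rho}$ is equidistributed modulo $q\Lambda_{e,\rho}$ for $q$ prime to $M$, with relative error $O(qN^{-\epsilon/4})$. Sift by the primes $p\le z$ outside $\Sigma$, using the fundamental lemma of the sieve. The local densities are at most $8/p$ and do not depend on $e$, and the relative error is $O(1/z)$.

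It remains to remove the points where $u$ and $t$ have a common prime factor $p>z$. Those with $p\nmid e$ lie in $p\Lambda_{e,\rho}$, and together form a proportion $O(1/z)$ of $\cB\cap\Lambda_{e,\rho}$. Each $p\mid e$ defines a sublattice of index $p$, and contributes a proportion $O(1/z)$. This gives the lower bound for $|\cA|$, and shows that $|\cA\cap\Lambda_{e,\rho}|=(1+O(z^{-1/2}))|\cA|/e$.

Now consider the other admissible pairs with $e\asymp D$. For these, $\Lambda_{e,\rho}$ has a nonzero vector of length at most $DN^{-1+\epsilon/3}$. Admissibility shows that $G$ does not vanish on this vector. So the vector lies in only $N^{o(1)}$ of our lattices, and there are at most $D^2N^{-2+2\epsilon/3+o(1)}\ll DN^{-\epsilon/4}$ such pairs. We use the standard fact that
\begin{equation}
\label{prim}
\begin{gathered}
\text{a lattice of index $I$ has $O(1+B/I)$ primitive points}\\
\text{in a symmetric convex set of area $B$.}
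\end{gathered}
\end{equation}
It bounds the total contribution of these pairs by $N^{2-\epsilon/5}$. This proves \eqref{TI}.

\medskip\noindent{\em Step 2: an upper bound.}
Let $\cD$ be a set of primes in $(z,N]$. Consider the points of $\cA$ with $G^\circ=rr'$, where
\begin{itemize}
\item $N^{1-4\epsilon}\le r\le N^{1+4\epsilon}$, and no prime of $\cD$ divides $r$,
\item $\gcd(r,t-\rho_0u)\le N^{1/2}$ for every integer root $\rho_0$ of $G(1,\cdot)$,
\item $r'$ has no prime factor below $N^{1/2}$.
\end{itemize}
For each $(r,\rho)$, apply an upper bound sieve of level $N^{1/10}$ to $\cA\cap\Lambda_{r,\rho}$, with the primes in $(z,N^{1/100}]$ not dividing $r$. The main term is $\ll(|\cA|/r)\prod_{z<p\le N}(1-\varrho(p)/p)$, and \eqref{TI} bounds the sum of the remainders.

To sum over $r$, use the bound $\sum_{r\le Z}h(r)\ll(Z/\log Z)\prod_{p\le Z}(1+h(p)/p)$ for multiplicative $h$ with $0\le h(p^j)\le3$ \cite[Theorem 01]{HT}. We find that for large $N$ the number of these points is
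\begin{equation}
\label{SW}
\ll\epsilon\,|\cA|\prod_{p\in\cD}\Bigl(1-\frac{\varrho(p)}p\Bigr).
\end{equation}
Here and in the next two steps, the implied constants do not depend on $\epsilon$.

\medskip\noindent{\em Step 3: the case $\nu=0$.}
Each irreducible factor of $f$ has a root modulo a positive proportion of the primes of type $0$. For a factor of degree at most $2$, consider the square of a Galois element acting on $V$ with order $3$. Suppose $f$ is irreducible and the claim fails. Then every element of order $3$ on $V$ has order $3$ on $A[2]$. So the image of $G_{\Q(V)}$ in $\mathrm{Aut}(A[2])$ has a coset consisting of $3$-cycles, and must be trivial. This forces $A[2]\cong V$, contrary to $\nu=0$.

List the irreducible factors of $G$ as $G_1,G_2,G_3$, each repeated according to its degree. Count the points of $\cA$ having distinct prime factors $p_i\mid G_i$ of type $0$, with
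$$
N^{3/5}\le p_i\le N^{7/10},\qquad N^{2-2\epsilon}\le p_1p_2p_3\le N^{2-\epsilon}.
$$
The corresponding pairs $(p_1p_2p_3,\rho)$ are admissible, and each point has $O(1)$ such triples. By \eqref{TI} and the Chebotarev theorem there are $\gg\epsilon|\cA|$ such points.

Apply \eqref{SW} with $r'=p_1p_2p_3$ and with $\cD$ the primes of type $0$ in $(N^{4\epsilon},N]$. The bound is $O(\epsilon^{1+c}|\cA|)$ for some $c>0$. So if $\epsilon$ is small, then for $\gg\epsilon|\cA|$ points the cofactor $G^\circ/(p_1p_2p_3)\le N^{1+3\epsilon}$ has a prime factor in $\cD$. Moving that prime into $r'$ gives the required factorization.

\medskip\noindent{\em Step 4: the case $\nu=1$.}
Now $f$ is irreducible, and $\varrho(p)=1$ for the primes of type $1$, which have density $1/2$. Sift the values $G^\circ$ by the primes of type $1$ in $(z,N^{2-2\epsilon})$, at level $N^{2-\epsilon}$. The lower bound function of the semilinear sieve is $\gg\sqrt{\sigma-1}$ at $\sigma\in[1,2]$ \cite[Theorem 11.13 and Chapter 14]{FI}. So $\gg\sqrt\epsilon\,|\cA|(\log z/\cL)^{1/2}$ points survive.

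Since $\psi(G^\circ)=-1$ and $G=N^{3+o(1)}$, each survivor has $G^\circ=rr'$, where $r'\ge N^{2-2\epsilon}$ is a prime of type $1$ and $r$ has no prime factor of type $1$. By \eqref{SW}, only $O(\epsilon|\cA|(\log z/\cL)^{1/2})$ of them have $r>N^{1-\epsilon}$. Again we fix a small $\epsilon$.

\medskip\noindent{\em Step 5: the number of prime factors.}
In both cases we have found $\gg|\cB|/(m\cL^{5/4})$ points. Van der Corput's inequality bounds $2^{\omega(uGG')}$ by a constant times $\sum\tau(e)^{O(1)}$, summed over squarefree $e\le N^{1/2}$ dividing $(uGG')^\circ$. So the mean of $2^{\omega(uGG')}$ on $\cB\cap\Lambda$ is $\cL^{O(1)}$. For large $C_1$, the points where it exceeds $\cL^{C_1}$ can be discarded.
\end{proof}

\section{Choosing the shield}
\label{aux}

For $c\in H^1(\Q,V)$, let $\f(c)$ be the product of the primes outside $\Sigma$ at which $c$ is ramified. There are $O(4^{\omega(e)})$ classes with $\f(c)=e$.

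By \eqref{cubic}, $c$ corresponds to a quadratic character $\chi_c$ of $K$, whose conductor has norm $O(\f(c)^2)$. For $p$ of type $1$, write $\chi_c(p)$ for its value at the prime of degree one above $p$. If $c$ is unramified at $p$, then $c_p=0$ if and only if $\chi_c(p)=1$.

The following lemma is Linnik's large sieve argument.

\begin{lem}
\label{linnik}
Suppose $z_0\le Z_0\le Z\le N^5$ and $0<\delta\le1$. Let $\cP\subset(Z_0,2Z_0]$ be a set of at least $Z_0/\cL$ primes of type $1$, and let $|a_p|\le1$. The number of $c$ with $\f(c)\le Z$ and $|\Av_{p\in\cP}\,a_p\chi_c(p)|\ge\delta$ is at most $(\cL/\delta)^{O(\log Z/\log Z_0)}$.
\end{lem}

\begin{proof}
There are $O(Z^2)$ classes with $\f(c)\le Z$. For two distinct ones, Landau's bound for character sums gives $\sum_{N\mathfrak a\le B}\chi_c\chi_{c'}(\mathfrak a)\ll Z^{O(1)}B^{1/2}$. By duality, if $B$ exceeds a suitable fixed power of $Z$, then
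$$
\sum_c\Bigl|\sum_{N\mathfrak a\le B}b_{\mathfrak a}\chi_c(\mathfrak a)\Bigr|^2\ll B\sum|b_{\mathfrak a}|^2 .
$$
Apply this to $(\sum_pa_p\chi_c(p))^h$, with $B=(2Z_0)^h$ and $h\asymp\log Z/\log Z_0$. The right side is $\ll(2Z_0)^hh!\,|\cP|^h$. Each class being counted contributes at least $(\delta|\cP|)^{2h}$ to the left side.
\end{proof}

\begin{prop}
\label{shield}
There is a shield $T\subset(z_0,2z_0]$, of size $k\asymp\log\cL$, such that:
\begin{enumerate}
\item every linear map $Y\to\F_2$ is localization at $q$ for at least $z/(2^k\cL)$ primes $q\in(z/2,z]$ of type $1$,
\item at most $|\Omega|/(m_T\cL^4)$ special points have $m_T\mid v$ and $\dim\coker\,\lambda_R\ne\nu$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $k=\lceil C_2\log\cL\rceil$, where $C_2$ is a large constant. Let $\cP$ be the set of primes in $(z_0,2z_0]$ satisfying the hypotheses of Lemma \ref{global}(3). By Lemma \ref{global}(2), $|\cP|\gg z_0/\log z_0$.

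Lemma \ref{linnik}, with $\delta$ a small negative power of $z_0$, shows that
$$
\Av_{p,p'\in\cP}\,a_pa'_{p'}\chi_{y_p}(p')\ll z_0^{-2c}
$$
for some $c>0$ and all $|a_p|,|a'_{p'}|\le1$. Distinct primes $p_1,\dots,p_k\in\cP$ form a shield exactly when $\prod_{i<j}(1+\chi_{y_{p_i}}(p_j))\ne0$. Expand this product. It has at most $2^{k^2}=z_0^{o(1)}$ terms, and the bound above applies to each nonconstant term. It follows that ordered shields of size $k$ in $\cP$ exist, and that for a uniformly random one,
\begin{equation}
\label{random}
\Av_T\prod_i\varphi_i(p_i)=\prod_i\Av_{p\in\cP}\,\varphi_i(p)+O(z_0^{-c})\qquad\text{whenever }0\le\varphi_i\le1 .
\end{equation}

For (1), it is enough that every nonzero $y\in Y$ has $|\Av_q\,\chi_y(q)|<2^{-k-1}$, averaged over the primes of type $1$ in $(z/2,z]$. By Lemma \ref{linnik}, only $\cL^{O(1)}$ classes with $\f\le z$ violate this inequality. By \eqref{random}, with probability $1-o(1)$ none of them is ramified at a prime of $T$. So (1) holds with probability $1-o(1)$.

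We turn to (2). From here on, the exponents in $\cL^{O(1)}$ do not depend on $C_2$. Suppose $\f(c)>1$ is rough. Call $c$ {\em exceptional} if $\Av_{p\in\cP}\,\chi_c(p)\ge1/2$. For $z\le Z\le N^5$, Lemma \ref{linnik} shows that $Z^{o(1)}$ exceptional classes have $\f(c)\le Z$. By \eqref{random}, a class that is not exceptional is trivial on $T$ with probability $O((3/4)^k)$.

Call the points counted in (2) {\em bad}. At a bad point, the group $C_R$ of \eqref{CR} has a nonzero element that is unramified at the primes dividing $r'$. This is clear if $\nu=0$, since $H_\ell=0$ at primes of type $0$.

If $\nu=1$, consider the class $\xi$ of \eqref{xi}. It is trivial on $T$ and ramified at $r'$. It lies in $H(\Sigma\cup R)$, because $\alpha\beta$ is divisible by just one prime of $K$ above each prime factor of $(GG')^\circ$, and that prime has degree one. Hence $C_R\ne0$, and at a bad point $\dim C_R\ge2$. Being unramified at $r'$ is one linear condition, so the claim follows.

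By Lemma \ref{global}(1), we can therefore attach to each bad point classes $c_i\in H(\Sigma\cup R_i)$, not both in $H(\Sigma)$, such that
$$
c_1+c_2\text{ is trivial on }T,\qquad\f(c_1)\le N^{1-\epsilon}.
$$

Project $\Omega$ to the triples $(x',u,t')$. The image lies in a box $\Omega'$ with sides of order $n$, $N$ and $n^4N$. The group $H(\Sigma\cup R_2)$ depends only on the projection, and has order $\cL^{O(1)}$ at special points.

The bad points over a given triple have $x$ in a single class modulo $m_T$, so there are $O(n/m_T)$ of them. To see this, use the second formula in \eqref{vv}. If $p\in T$ divided both $v$ and the coefficient of $x$, then $p\mid uf(x')$ and $G'\equiv u^3f(x')^2\equiv0\pmod p$, contrary to roughness.

\medskip\noindent{\em Case 1: $c_1\in H(\Sigma)$.}
Then $c_2$ is trivial on $T$, and $1<\f(c_2)\mid uG'$. Let $\Theta_1$ be the proportion of triples in $\Omega'$ lying under such a point. A rough squarefree $e\le N^5$ divides $uG'$ for a proportion $\ll e^{o(1)}(1/e+1/N)\ll e^{-1/6}$ of $\Omega'$. Treating the exceptional classes separately, we get
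$$
\Av_T\,\Theta_1\ll\cL^{O(1)}(3/4)^k+z^{-1/7}.
$$
The number of bad points in this case is $\ll\Theta_1|\Omega'|n/m_T$.

\medskip\noindent{\em Case 2: $c_1\notin H(\Sigma)$.}
Let $J$ be the function on $\Omega'$ that counts these bad points. By Cauchy--Schwarz, $\sum J^2$ is at most $\cL^{O(1)}$ times the number of ordered pairs of them with the same projection and the same $c_2$. Let such a pair have first coordinates $x,\tilde x$ and classes $c_1,\tilde c_1$. Then $c_1+\tilde c_1$ is trivial on $T$.

View the two forms $G,\tilde G$ as forms in $(u,t')$. The roots of $G$ are $\theta_i^2+a+x(\theta_i-x')$, where the $\theta_i$ are the roots of $f$. So for given $x$ and $x'$, at most nine values of $\tilde x$ give a common root. These pairs number $O(|\Omega'|n/m_T)$.

For the other pairs the resultant is nonzero and less than $z$, so $e=\f(c_1)$ and $\tilde e=\f(\tilde c_1)$ are coprime. There are $O(n^3/m_T)$ choices for $(x',x,\tilde x)$. Given these and $e,\tilde e$, the conditions $m_T\mid v$, $e\mid G$, $\tilde e\mid\tilde G$ put the primitive vector $(u,t')$ in one of at most $3^{\omega(e\tilde e)}$ lattices of index $m_Te\tilde e$. This index is less than $N^2$, since $e,\tilde e\le N^{1-\epsilon}$. So \eqref{prim} gives
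$$
\sum J^2\le\cL^{O(1)}|\Omega'|\Bigl(\frac n{m_T}\Bigr)^2\Bigl(\frac{m_T}n+\Theta_2\Bigr),\qquad
\Theta_2=\sum_c\frac{6^{\omega(\f(c))}}{\f(c)} .
$$
Here $c=c_1+\tilde c_1$ runs over the classes trivial on $T$ with $\f(c)$ rough and $1<\f(c)\le N^2$. As before, $\Av_T\,\Theta_2\ll\cL^{O(1)}(3/4)^k+z^{-1/2}$.

\medskip
Finally, $n|\Omega'|\ll\cL|\Omega|$ and $m_T=n^{o(1)}$. By Cauchy--Schwarz, the total number of bad points is at most
$$
\cL^{O(1)}\bigl(\Theta_1+(m_T/n+\Theta_2)^{1/2}\bigr)|\Omega|/m_T .
$$
If $C_2$ is large, Markov's inequality shows that (2) holds with probability $1-o(1)$.
\end{proof}

\section{Separating the linear factor}
\label{separate}

Put $N_1=n^6N$, and let $\|\cdot\|$ be the Gowers norm $U^9[N_1]$, as in \cite{GT}. The functions $\Phi$ and $\Phi'$ in the next proposition are completely arbitrary.

\begin{prop}
\label{decouple}
Suppose $\Phi,\Phi':\Z^3\to[-1,1]$ and $h:\Q\to[-1,1]$, with $h$ supported on $[N_1]$. For every positive integer $m\le n$,
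$$
\Av_\Omega\,\Phi(x,u,t)\,\Phi'(x',u,t')\,h(v/m)\ll\cL\,\bigl(n^{-1}+n^{15}\|h\|\bigr)^{1/8}.
$$
\end{prop}

\begin{proof}
Replace $t$ by $t+yu$, and average over $y\in\{M,2M,\dots,n^2M\}$. This changes the left side by $O(n^{-2})$. Now for fixed $(u,t)$, the factor $\Phi$ depends only on $(x,y)$, and the factor $\Phi'$ only on $(x',y+xx')$.

Form the bipartite graph with an edge from $(x,y)$ to $(x',y+xx')$ for each $(x,x')\in\Pi$ and each $y$. It has $O(n^3)$ vertices, all of degree $O(n)$, and $\gg n^4/\cL$ edges. By \eqref{vv}, the linear form attached to an edge $e$ is
$$
v_e=(x'-x)(t+\sigma_eu),\qquad\sigma_e=y-x^2-a-\frac{f(x)}{x'-x}.
$$
By the choice of $\Pi$, the numbers $\sigma_e$ are distinct and nonzero.

Let $B=B(u,t)$ be the adjacency matrix with the weights $h(v_e/m)$. The average we must bound is $\ll(\cL/n)\,\Av_\cB\|B\|_{\mathrm{op}}$. We have $\|B\|_{\mathrm{op}}^8\le\mathrm{Trace}(B^8)$, and this trace is the sum of $\prod h(v_e/m)$ over closed walks of length $8$.

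A walk that repeats each of its edges uses at most four edges. There are $O(n^7)$ such walks. Each of the other $O(n^{11})$ walks has an edge $e$ that occurs only once. Then $v_e$ is not proportional to any of the other seven forms of the walk, nor to $u$ or $t$.

Work modulo a prime $N'\asymp n^8N$, and write the indicator function of $\cB$ as a function of $u$ times a function of $t$. Nine applications of Cauchy--Schwarz (the generalized von Neumann inequality \cite{GT}) bound the average over $(\Z/N'\Z)^2$ by $\|h\|$. So the average over $\cB$ is $O(n^{12}\|h\|)$. Hence $\Av_\cB\|B\|_{\mathrm{op}}^8\ll n^7+n^{23}\|h\|$, and H\"older's inequality completes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}
\label{proofsect}

Fix $T$ as in Proposition \ref{shield}. Note that $m_T$ and $2^{k^2}$ are both $n^{o(1)}$. Define
$$
b_0(r)=1_{r\text{ rough}}\prod_{p\le z}(1-1/p)^{-1},\qquad
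b_1(r)=1_{r\text{ a prime of type }0}\cdot3\log r .
$$

\begin{lem}
\label{AP}
Suppose $4\Delta\mid D$, $0<D\le\exp(\cL^{1/15})$ and $Z\le N_1$. For $i=0,1$ and every residue class $c$,
$$
\sum_{r\le Z,\ r\equiv c\ (D)}b_i(r)=1_{(c,D)=1}\,(1+i\psi(c))\frac Z{\varphi(D)}+O\bigl(Z\exp(-\cL^{1/3})+N^{2/3}\bigr).
$$
\end{lem}

\begin{proof}
We may assume $Z\ge N^{1/2}$. For $i=0$ this is the fundamental lemma of the sieve.

For $i=1$, the indicator function of the primes of type $0$ is $(1+\psi-\chi_2)/3$, where $\chi_2$ is the two-dimensional character of $S_3$. This character is induced from a cubic character of $\Q(\sqrt\Delta)$ that is inverted by conjugation. So its twists by Dirichlet characters are induced from non-real Hecke characters, which have no exceptional zeros. The terms $1$ and $\psi$ lead to Dirichlet $L$-functions, whose real zeros are controlled by our choice of $N$. The lemma now follows from the prime number theorem for Hecke characters \cite[Theorems 5.13 and 5.35]{IK}.
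\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let
$$
g_0(r)=\Av_q\,q\,b_0(r/q),
$$
averaged over the primes $q\in(z/2,z]$. All our functions are zero at non-integers. At most one $q$ contributes to $g_0(r)$, so $g_0\le\cL$.

We can apply Proposition \ref{sieve} with $m=m_Tq$ to all but $O(kn^2/z_0)=o(|\Pi|)$ pairs in $\Pi$. It shows that the special points contribute $\gg\cL^{-2}$ to $\Av_\Omega\,m_T\,g_0(v^\circ/m_T)$. By Proposition \ref{shield}(2), the same is true of the special points with $\dim\coker\,\lambda_R=\nu$.

Define the {\em signature} of a set of primes to be the multiset of the pairs
$$
\bigl(\dim U_\ell,\ \ker(Y\to U_\ell)\bigr)
$$
for $\ell$ in the set. At special points $|R|=O(k)$, so there are $2^{O(k^2)}$ possibilities for the signatures of $R_1$ and $R_2$. Among the points just considered, fix the pair of signatures that contributes most.

Let $\Phi(x,u,t)$ be the indicator function of the conditions that $\gcd(u,t)=1$, that $G^\circ$ is rough, and that $R_1$ has the chosen signature. Define $\Phi'(x',u,t')$ in the same way, using $uG'$ and $R_2$. Then
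\begin{equation}
\label{mainterm}
\Av_\Omega\,\Phi\,\Phi'\,g_0(v^\circ/m_T)\ge n^{-o(1)} .
\end{equation}

Every point with $\Phi\Phi'=1$ is rough. At all these points, $\lambda_R$ has cokernel of dimension $\nu$ and has the same kernel $Y_0$. Let $j=\dim Y_0$, so that $\sum_{\ell\in R}\dim U_\ell=k-j+\nu$. If also $m_T\mid v$, then \eqref{sign} gives
\begin{equation}
\label{parity}
\psi(v^\circ/m_T)=(-1)^\nu(-1)^{k-j+\nu}(-1)^k=(-1)^j .
\end{equation}

Choose $j$ linear forms on $Y$ that restrict to a basis of the dual of $Y_0$. Let $\cQ$ be the set of products $q_0q_1\cdots q_j$ of primes in $(z/2,z]$, where $q_0$ has type $0$, and for $i\ge1$ the prime $q_i$ has type $1$ and localization at $q_i$ is the $i$-th form. By Proposition \ref{shield}(1), $|\cQ|\ge2^{-O(k^2)}z^{j+1}$. On $[N_1]$ define
$$
g_1(r)=\Av_{q\in\cQ}\,q\,b_1(r/q),\qquad g=g_1-(1+(-1)^j\psi)\,g_0 .
$$

We check the hypotheses of Proposition \ref{gowers} for $g$, with $\delta=n^{-20}$. By the choice of $\gamma$ we have $\log(1/\delta')\ll\cL^{1/50}$. The function $g$ is a sum of $O(k)$ Dirichlet convolutions, whose first factors are supported on dyadic intervals between $z/2$ and $N^{o(1)}$. All the factors, and $g$ itself, are bounded by $2^{O(k^2)}$.

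The sum of $g$ over any arithmetic progression is $O(N_1\exp(-\cL^{1/30}))$. This is trivial if the common difference exceeds $\exp(\cL^{1/20})$. Otherwise, split the progression into classes modulo a multiple $D$ of $4\Delta$, and apply Lemma \ref{AP} for each $q$. The main terms cancel, because every $q$ is prime to $D$ and $\psi=(-1)^j$ on $\cQ$.

We conclude that $\|g\|\le n^{-20}$. Since $v/v^\circ$ is constant on $\Omega$, Proposition \ref{decouple} gives
$$
\Av_\Omega\,\Phi\,\Phi'\,g(v^\circ/m_T)\ll n^{-1/8+o(1)} .
$$
Comparing with \eqref{mainterm} and \eqref{parity}, we find a point of $\Omega$ with $\Phi\Phi'=1$ and $g_1(v^\circ/m_T)>0$. At this point
$$
v^\circ=m_T\,q_0q_1\cdots q_j\,r,
$$
where $r$ is a prime of type $0$.

Consider $d=-uvGG'$ at this point. Apart from primes of type $0$, for which $U_\ell=0$, the primes outside $\Sigma$ where $d$ has odd order form the disjoint union of $T$, $R$ and $\{q_1,\dots,q_j\}$. By the choice of the $q_i$, the map $\lambda_{R\cup\{q_1,\dots,q_j\}}$ is injective with cokernel of dimension $\nu$. If $\nu=1$, then $P$ is well placed, and it is divisible by $2$ locally at each $p\in T$ by the remark after \eqref{xi}. So Proposition \ref{crit} shows that $\Sel_{2^\infty}(E^d/\Q)$ is finite.

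Lemma \ref{local}(2), applied at two primes of $T$, shows that the torsion of $A^d(\Q)$ is killed by $2$. Hence $P$ has infinite order. Finally, the squarefree part of $d$ is divisible by $m_T$, which tends to infinity with $N$.
\end{proof}

\section{Further questions}
\label{last}

\subsection{Smaller Galois images}
Theorem \ref{main} separates two curves as soon as one of them has surjective mod $2$ representation. We have not treated pairs where neither does. The proof uses primes of type $0$ for the large factor of $v$, and primes of type $1$ for the shield.

\subsection{Other number fields}
We used the real place in Lemma \ref{datum} to make the Selmer parity even. Over a totally imaginary field, all twists of $E$ and $A$ may have odd parity. One would then need twists of $A$ with two independent points, and the family of \S\ref{family} does not provide them.

\subsection{A fixed odd prime}
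Corollary \ref{fin} excludes all but finitely many $n$, but says nothing about a given odd prime $p$. In particular, we do not prove the conjecture of Mazur and Rubin \cite[\S7]{MR} that $p$-Selmer near-companions have isomorphic $p$-torsion. A positive answer to the following question would give that conclusion for exact companions of $E$.

\begin{ques}
Suppose $p$ is odd and $E[p]\not\cong A[p]$. Is there a $d$ such that $\Sel_p(E^d/\Q)$ and $\Sel_p(A^d/\Q)$ have different dimensions? When $E[p]$ is irreducible, can one find it among the twists of Theorem \ref{main}?
\end{ques}

\appendix
\section{Gowers norms of bilinear sums}
\label{app}

The following proposition isolates the bilinear part of Leng's argument for the primes \cite{leng}. See also \cite{teravainen}.

\begin{prop}
\label{gowers}
There is an absolute constant $C_0\ge1$ with the following property. Let $0<\delta<1/10$ and $\delta'=\exp(-\log^{C_0}(1/\delta))$. Suppose $g:[Z]\to\mathbf R$ satisfies:
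\begin{enumerate}
\item $|g|\le1/\delta$, and on $[Z]$ the function $g$ is a sum of at most $1/\delta$ Dirichlet convolutions $\lambda*\mu$ with $|\lambda|,|\mu|\le1/\delta$,
\item each $\lambda$ is supported on an interval $(Q,2Q]$ with $1/\delta'\le Q\le\delta'Z$,
\item $|\sum_{r\in I}g(r)|\le\delta'Z$ for every arithmetic progression $I\subset[Z]$.
\end{enumerate}
Then $\|g\|_{U^9[Z]}\le\delta$.
\end{prop}

We use the terminology of \cite{leng}. Write $B$ for quantities bounded by $\exp(\log^{O(1)}(1/\delta))$, possibly different at each occurrence. Call a nilsequence $F(p(\cdot)\Gamma)$ on $J/\Gamma$ {\em controlled} if its degree and number of variables are $O(1)$, $\dim J\le\log B$, and its complexity and Lipschitz norm are at most $B$. Let $J_{(s)}$ be the lower central series of $J$. We need the following results.

\begin{itemize}
\item[(a)] \cite[Theorem 1.2]{LSS}. If $|g|\le B$ and $\|g\|_{U^9[Z]}\ge1/B$, then $g$ has correlation at least $1/B$ on $[Z]$ with a controlled nilsequence of degree $8$.

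\item[(b)] \cite[Theorem 4]{leng}. Suppose $J$ has step $s$, and $F$ has a nonzero $J_{(s)}$-frequency $\zeta$ of size at most $B$. Suppose the controlled nilsequence $F(p(\cdot)\Gamma)$ has mean of size at least $1/B$ on a box. Then either some side of the box is at most $B$, or there are horizontal characters $\eta_i$ of size at most $B$ such that each $\eta_i\circ p$ has smoothness norm at most $B$ on the box, and $\zeta$ vanishes on $(\bigcap\ker\eta_i)_{(s)}$.

\item[(c)] \cite[Appendices A and B]{leng}. Up to an error $1/B$, a controlled nilsequence is a sum of at most $B$ controlled nilsequences having vertical frequencies of size at most $B$. If horizontal characters $\eta_i$ of size at most $B$ satisfy $\|\eta_i\circ p\|_{C^\infty[Z]}\le B$, then $p=p_1p_2p_3$, where $p_1$ is $(B,Z)$-smooth, $p_2$ takes values in $\bigcap\ker\eta_i$, and $p_3$ is $B$-rational. Passing to $B$-rational subgroups, conjugates and quotients preserves bounds of this shape.
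\end{itemize}

\begin{proof}[Proof of Proposition \ref{gowers}]
Suppose $\|g\|_{U^9[Z]}>\delta$. By (a), there are a progression $I\subset[Z]$ and a controlled nilsequence $\Psi(r)=F(p(r)\Gamma)$, of step $s\le8$, such that
\begin{equation}
\label{corr}
\Bigl|\sum_{r\in I}g(r)\Psi(r)\Bigr|\ge Z/B .
\end{equation}
We will show that if $s\ge1$, then \eqref{corr} also holds with smaller step, for some other $I$ and $\Psi$. After at most eight repetitions $\Psi$ is constant, which contradicts (3) if $C_0$ is large.

By (c), we may assume that $F$ has a vertical frequency $\zeta$. If $\zeta=0$ we pass to $J/J_{(s)}$, so suppose $\zeta\ne0$. One of the convolutions $\lambda*\mu$ also satisfies \eqref{corr}.

The common difference of $I$ is at most $B$. Split $(Q,2Q]$ and $[Z/Q]$ into progressions with this difference and relative length $1/B$. Discard the products of progressions on which $qr$ crosses an endpoint of $I$. We obtain progressions $I_1,I_2$ with
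$$
|\Av_{q\in I_1,\,r\in I_2}\,\lambda(q)\mu(r)\Psi(qr)|\ge1/B .
$$
Two applications of Cauchy--Schwarz give
$$
\bigl|\Av_{q,q'\in I_1,\ r,r'\in I_2}\,\Psi(qr)\overline{\Psi(qr')}\,\overline{\Psi(q'r)}\Psi(q'r')\bigr|\ge1/B .
$$

This is the mean of a controlled nilsequence on $J^4$ with frequency $(\zeta,-\zeta,-\zeta,\zeta)$. If $C_0$ is large, hypothesis (2) rules out the first alternative in (b). So we obtain horizontal characters $\eta_i=(\eta_{i1},\dots,\eta_{i4})$ for which
$$
\eta_{i1}p(qr)+\eta_{i2}p(qr')+\eta_{i3}p(q'r)+\eta_{i4}p(q'r')
$$
has smoothness norm at most $B$ on $I_1^2\times I_2^2$.

Multiply $\eta_i$ by a suitable positive integer at most $B$. Then, in the variables $q,q',r,r'$, the coefficient of each monomial $(qr)^l$, $(qr')^l$, $(q'r)^l$, $(q'r')^l$ with $l\ge1$ is within $B/Z^l$ of an integer. These monomials are distinct, so $\|\eta_{ij}\circ p\|_{C^\infty[Z]}\le B$ for all $i$ and $j$.

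Let $J'=\bigcap_{i,j}\ker\eta_{ij}$. Every $\eta_i$ vanishes on $J'\times1\times1\times1$, so $\zeta$ vanishes on $J'_{(s)}$. Factor $p=p_1p_2p_3$ as in (c). Split $I$ into at most $B$ progressions on which $p_1$ is nearly constant and $p_3\Gamma$ is constant. On each of them $\Psi$ is, up to a negligible error, a controlled nilsequence on a rational conjugate of $J'$, invariant under the central subgroup $J'_{(s)}$. It therefore comes from a nilmanifold of step less than $s$. One of these progressions satisfies \eqref{corr}.
\end{proof}

\end{document}
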